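\documentclass[a4paper,10pt]{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,mathrsfs}
\usepackage[colorlinks]{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\D}{\mathcal D}
\newcommand{\Lin}{\mathcal L}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\jb}[1]{\langle #1\rangle}

\begin{document}

\title[Global solutions of cubic NLS using metric entropy]{Almost sure global well-posedness and scattering for the three-dimensional cubic Schr\"odinger equation using metric entropy}
\author{Claude}
\date{Autonomous unpublished manuscript}

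\begin{abstract}
We consider the defocusing cubic Schr\"odinger equation on $\R^3$ with initial data given by the Wiener randomization of a large function $f$ below the critical space $H^{1/2}$. If $|\widehat f(\xi)|\lesssim\jb{\xi}^{-3/2-S}$, we show that the solution is almost surely global for $S>\frac18$, with no symmetry assumption. If $f$ is also radial, the solution is global and scatters for every $S>0$. Scattering also holds for every radial $f\in H^S$ with $S>\frac14$, and for a non-radial class with $S>\frac18$. Earlier large data results for this problem required $f$ to be radial and $S>\frac{17}{40}$. The main new tool is deterministic: approximate solutions with a common initial value and energy $E$ form a set of metric entropy about $E^{3/2}$. As a consequence, the nonlinear part of the solution cannot draw much energy from the random linear waves.
\end{abstract}

\maketitle
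\tableofcontents

\section{Introduction}

This paper concerns the long time behavior of the defocusing cubic Schr\"odinger equation
\begin{equation}\label{eq:nls}
\begin{cases}(i\partial_t+\Delta)u=|u|^2u\qquad\text{on }\R\times\R^3,\\ u(0)=f^\omega=\sum_{k\in\Z^3}g_k(\omega)Q_kf .\end{cases}
\end{equation}
Here $Q_k$ localizes to the unit ball around the frequency $k$, and the $g_k$ are independent sub-Gaussian variables; see Section~\ref{sec:random}. The scaling of the equation preserves the $\dot H^{1/2}$ norm, and the deterministic problem is ill-posed in $H^S$ for $S<\frac12$ \cite{CCT}. The randomization does not make $f$ smoother. Nevertheless, \eqref{eq:nls} almost surely has a local solution for every $f\in L^2$. We ask whether this solution is global when $f$ is large. The energy is infinite, and the only conserved quantity available, the mass, lies half a derivative below scaling.

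\subsection{History and background}
The use of random data below the deterministic threshold goes back to Bourgain \cite{Bou96} and to Burq and Tzvetkov \cite{BT}. For \eqref{eq:nls} with $f\in H^S$, B\'enyi, Oh, and Pocovnicu \cite{BOP15} obtained local solutions and small data scattering for $S>\frac14$. Their global result for large data was conditional on an a priori bound for the critical norm. Higher order expansions lowered the local threshold to $\frac16$ in \cite{BOP19}, and to $0$ in the work of Casteras, F\"oldes, and Uraltsev \cite{CFU}. Casteras, F\"oldes, Oliveira, and Uraltsev \cite{CFOU}, whose paper was our starting point, extended this local theory to general dispersion relations. Pocovnicu and Wang \cite{PW} constructed local solutions for all $f\in L^2(\R^3)$ by working in $L^4_x$.

Much less is known for large data and long times. For the energy-critical equation on $\R^4$ and radial $f$, almost sure scattering was proved by Killip, Murphy, and Visan \cite{KMV} and by Dodson, L\"uhrmann, and Mendelson \cite{DLM}. For \eqref{eq:nls} it was proved independently by Camps \cite{Cam} and by Shen, Soffer, and Wu \cite{SSW}, again for radial $f$, and with $S$ slightly below $\frac12$. The range in \cite{SSW} is $S>\frac{17}{40}$, and the authors ask whether it can be extended to $\frac13$ or even $\frac16$. There are non-radial results for other randomizations, such as \cite{PRT} for Hermite expansions and \cite{Spi,SSW2} for energy-critical equations.

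On the deterministic side, global well-posedness and scattering hold for $S>\frac12$. Following \cite{CKSTT04} and several improvements, this was shown by Dodson \cite{Dod} for radial data, and recently by Su and Zhao \cite{SZ} in general.

\subsection{Statement of main result and contextual remarks}

\begin{theorem}\label{thm:main}
Let $f\in L^2(\R^3)$ satisfy one of the following conditions.
\begin{enumerate}
\item[(a)] $f$ is radial and $\|Q_kf\|_{L^2}\lesssim\jb{k}^{-\alpha}$ for some $\alpha>\frac32$.
\item[(b)] $f$ is radial and $f\in H^S$ for some $S>\frac14$.
\item[(c)] $\|Q_kf\|_{L^1}\lesssim\jb{k}^{-\alpha}$ for some $\alpha>\frac{13}8$.
\item[(d)] $\|Q_kf\|_{L^2}\lesssim\jb{k}^{-\alpha}$ for some $\alpha>\frac{13}8$.
\end{enumerate}
Then almost surely \eqref{eq:nls} has a unique solution $u\in C(\R;L^2)\cap L^8_{\rm loc}(\R;L^4)$, and
\[
u-e^{it\Delta}f^\omega\in C(\R;H^1(\R^3)).
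\]
In cases {\rm(a)}, {\rm(b)}, and {\rm(c)} there almost surely exist $v_\pm\in H^1$ such that
\[
\lim_{t\to\pm\infty}\big\|u(t)-e^{it\Delta}(f^\omega+v_\pm)\big\|_{H^1}=0 .
\]
\end{theorem}

To interpret the exponents, take $|\widehat f(\xi)|\approx\jb{\xi}^{-\alpha}$ with an arbitrary phase, and take Gaussian $g_k$. This is the Euclidean counterpart of the usual random Fourier series, and $f^\omega\in H^s$ exactly when $s<\alpha-\frac32$. For radial profiles of this kind, (a) covers the whole range in which the data have finite mass. Cases (c) and (d) reach every regularity above $\frac18$ with no symmetry or moment condition. To our knowledge they are the first large data global results for \eqref{eq:nls} with non-radial supercritical profiles. Case (b) goes beyond the value $\frac13$ proposed in \cite{SSW}.

We do not treat an arbitrary non-radial $f\in H^S$. Such a function may involve only one variable $g_k$ at each dyadic scale, and our argument needs many of them. We also leave open scattering in case (d), and general radial $f\in H^S$ with $S\le\frac14$.

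All four cases follow from one criterion. Let $z_M$ be the part of $e^{it\Delta}f^\omega$ coming from $|k|\approx M$, as defined in \eqref{eq:zM}.

\begin{theorem}\label{thm:crit}
Let $I=[0,T_0]$ or $I=[0,\infty)$, and let $f\in H^S$ with $S>0$. Let $\frac12<\beta<1$ and $\alpha+\beta>2$. Assume that
\begin{equation}\label{eq:hyp}
\|Q_kf\|_{L^2}\lesssim\jb{k}^{-\alpha},\qquad \sup_MM^\beta\|z_M\|_{L^2(I;L^\infty)}<\infty\quad\text{almost surely}.
\end{equation}
Then almost surely \eqref{eq:nls} has a unique solution $u\in C(I;L^2)\cap L^8(I;L^4)$. The function $e^{-it\Delta}u(t)-f^\omega$ belongs to $C(I;H^1)$, and it converges in $H^1$ as $t\to\infty$ if $I=[0,\infty)$.
\end{theorem}

\subsection{Outline of the argument}
We remove the linear waves above a large frequency $L$, setting $w=u-\sum_{M>L}z_M$, and we show that the energy of $w$ stays below $L^2$. This bootstrap, combined with an interaction Morawetz estimate, follows \cite{Cam,SSW}.

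\subsubsection*{First step}
The bilinear virial identity of Planchon and Vega \cite{PV} gives $\|w\|_{L^8_tL^4_x}^8\lesssim L^3$, together with a bilinear estimate between $w$ and free waves on arbitrarily long intervals. The main contribution of $z_M$ to the energy increment is
\begin{equation}\label{eq:model}
\im\iint|w|^2w\,\Delta\overline{z_M}\,dx\,dt .
\end{equation}
Earlier works bound such terms using only space-time norms of $z_M$, which allows $w$ to be perfectly correlated with $z_M$. If $w$ were independent of $z_M$, then \eqref{eq:model} would be a sub-Gaussian variable of size $M^{1-\alpha}L$.

\subsubsection*{Second step}
Of course $w$ depends on $z_M$, and stability theory gives only a Lipschitz constant $\exp(CL^3)$. We show instead that, as $z_M$ varies, $w$ takes at most $\exp(M^\delta L^3)$ essentially different values (Proposition~\ref{prop:entropy}). By the orthonormal Strichartz estimates of \cite{FLLS,FS}, the linearized equation has about $L^3$ directions in which it is not a small perturbation of the free equation. These directions depend on the solution, so we record the corresponding coordinates one time interval after another. The idea is related to determining modes \cite{FP} and to the use of Lieb--Thirring inequalities for the dimension of attractors \cite{Lie,CFT}. Here dispersion takes the place of dissipation.

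\subsubsection*{Third step}
A union bound over these values of $w$ costs the square root of the entropy. Hence \eqref{eq:model} is at most about $M^{1-\alpha}L^{5/2}$. H\"older's inequality gives the other bound $M^{1-\beta}L^{3/2}$. Their geometric mean is $L^2M^{(2-\alpha-\beta)/2}$, and this closes the bootstrap.

\subsection*{Organization of the paper}
Section~\ref{sec:setup} fixes the notation. Section~\ref{sec:linear} contains the linear estimates, and Section~\ref{sec:norms} introduces the norm in which we compare solutions. Sections~\ref{sec:multi} and~\ref{sec:prob} give the multilinear and probabilistic estimates. The entropy bound is proved in Section~\ref{sec:code}, and both theorems in Section~\ref{sec:proof}. Two consequences of the local conservation laws are proved in the appendix.

\section{Notation and setup}\label{sec:setup}

\subsection{Conventions}
We write
\[
F(a)=|a|^2a,\qquad F'(a)b=2|a|^2b+a^2\bar b,\qquad \D h(t)=-i\int_0^te^{i(t-s)\Delta}h(s)\,ds .
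\]
A solution is a function satisfying $u=e^{it\Delta}u(0)+\D F(u)$. Spatial norms are denoted by $\|\cdot\|_p$, and $L^qL^r$ stands for $L^q_tL^r_x$. For a time interval $J$, the norm $\|\cdot\|_{L^2(J)}$ is taken over $J\times\R^3$.

The letters $K,L,M,N,\lambda$ denote dyadic integers. The smooth Littlewood--Paley projections are $P_{\le K}$ and $P_K$, where $P_{\le K}$ is supported in $|\xi|\le2K$, $P_1=P_{\le1}$, and $P_{\le1/2}=0$. The sharp projection onto $M/8\le|\xi|\le4M$ is $\widetilde P_M$.

\subsection{Randomization}\label{sec:random}
Let $\psi\ge0$ be smooth, even, supported in the unit ball, and such that $\sum_k\psi(\xi-k)=1$. Let $Q_k=\psi(-i\nabla-k)$. The $g_k$ are independent complex variables with $\E e^{\re(ag_k)}\le e^{C|a|^2}$ for all $a\in\mathbb C$. Standard Gaussians and random signs are examples. Then
\begin{equation}\label{eq:tail}
\PP\Big(\Big|\sum_kc_kg_k\Big|>\gamma\|c\|_{\ell^2}\Big)\le4e^{-c_0\gamma^2}\qquad(\gamma>0)
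\end{equation}
for some $c_0>0$. Let $\Lambda_1=\{|k|\le1\}$ and $\Lambda_M=\{M/2<|k|\le M\}$ for $M\geq 2$. We set
\begin{equation}\label{eq:zM}
z_M=\sum_{k\in\Lambda_M}g_ke^{it\Delta}Q_kf,\qquad \sigma_M=\Big(\sum_{k\in\Lambda_M}|e^{it\Delta}Q_kf|^2\Big)^{1/2}.
\end{equation}
For $M\ge4$ the frequencies of $z_M$ lie in $M/4\le|\xi|\le2M$.

\subsection{Regular and controlled samples}
In the setting of Theorem~\ref{thm:crit}, fix $\delta>0$ with
\begin{equation}\label{eq:delta}
\delta<S,\qquad\beta\ge\tfrac12+3\delta,\qquad\alpha+\beta\ge2+3\delta .
\end{equation}

\begin{definition}
A sequence $g=(g_k)$ is \emph{$R$-regular} if $|g_k|\le R\jb{k}$ and, for all $M$, all $K\le2^{-10}M$, and all $\phi\in L^2$,
\begin{align}
\|z_M\|_{L^\infty L^2}+\|z_M\|_{L^\infty L^\infty}&\le RM^{-\delta},\label{eq:Z1}\\
\|z_M\|_{L^2(I;L^\infty)}&\le RM^{-\beta},\label{eq:Z2}\\
\|z_K\,e^{it\Delta}\widetilde P_M\phi\|_{L^2(I)}&\le RM^{(\delta-1)/2}\|\phi\|_2 .\label{eq:Z3}
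\end{align}
\end{definition}

By interpolation, the norms of $z_M$ in $L^4L^4$, $L^8L^4$, and $L^\infty L^p$ ($p\ge2$) over $I$ are then summable in $M$. The truncation $g^N=(g_k\mathbf 1_{|k|\le N})$ of an $R$-regular sequence is again $R$-regular.

If $g$ is finitely supported, the initial datum lies in every $H^m$. By conservation of mass and energy, \eqref{eq:nls} then has a global solution $u$ that lies in every $C^1(\R;H^m)$. For $L\ge2^{10}$ we set
\[
y=\sum_{K>L}z_K,\qquad w=u-y,\qquad w_M=w+\sum_{L<K<M}z_K\quad(M>L).
\]

\begin{definition}
A finitely supported $R$-regular sequence is \emph{controlled on $[0,T]\subset I$} if $\|\nabla w(t)\|_2\le2L$ for $0\le t\le T$.
\end{definition}

Implicit constants may depend on $f$, $R$, $I$, and the exponents, but not on $L$, $M$, $N$, or $T$. Conservation of mass and \eqref{eq:Z1} show that a controlled sequence satisfies
\begin{equation}\label{eq:basic}
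\|w\|_{L^\infty L^2}\lesssim1,\qquad\|\nabla w(0)\|_2\lesssim L^{1-\delta},\qquad\|\nabla w_M\|_{L^\infty L^2}\lesssim M .
\end{equation}

\section{Linear estimates}\label{sec:linear}

We use the Strichartz estimates in $L^2L^6$, $L^{8/3}L^4$, and $L^{10/3}L^{10/3}$ \cite{KT}. We also use their extension to orthonormal families.

\begin{theorem}[Frank--Sabin \cite{FS}]\label{thm:FS}
Let $1\le q<2$ and $\frac2p+\frac3q=3$. For every orthonormal family $(\phi_j)$ in $L^2(\R^3)$ and all scalars $a_j$,
\[
\Big\|\sum_ja_j|e^{it\Delta}\phi_j|^2\Big\|_{L^p(\R;L^q)}\lesssim_q\|a\|_{\ell^{2q/(q+1)}}.
\]
\end{theorem}

The first proposition of this section counts the free waves that interact strongly with a given weight. The second one will be used to verify \eqref{eq:hyp}.

\begin{proposition}[Rank estimate]\label{prop:rank}
Let $\epsilon>0$ and $M^{-1}\le\eta\le1$. Let $W$ be a function on $J\times\R^3$ whose norms in $L^4L^4$, $L^8L^4$, and $L^\infty L^6$ are at most $M^2$. Then there is an orthogonal projection $\Pi$ on $L^2(\R^3)$ with
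\[
\operatorname{rank}\Pi\lesssim_\epsilon M^\epsilon\eta^{-8}\big(1+\|W\|_{L^8L^4}^8\big)
\]
such that $\|We^{it\Delta}\phi\|_{L^2(J)}\le\eta\|\phi\|_2$ whenever $\Pi\phi=0$.
\end{proposition}

\begin{proposition}[Square function estimates]\label{prop:square}
Let $8\le r<\infty$ and $\epsilon>0$.
\begin{enumerate}
\item[(i)] If $f\in H^S$ is radial, then $\|\sigma_M^2\|_{L^1(\R;L^r)}\lesssim M^{-1-2S}$.
\item[(ii)] If $\|Q_kf\|_2\lesssim\jb{k}^{-\alpha}$ and $I$ is bounded, then $\|\sigma_M^2\|_{L^1(I;L^r)}\lesssim M^{9/4-2\alpha+\epsilon}$.
\item[(iii)] If $\|Q_kf\|_1\lesssim\jb{k}^{-\alpha}$, the bound in {\rm(ii)} holds with $I=[0,\infty)$.
\end{enumerate}
\end{proposition}

\subsection{Proof of Proposition \ref{prop:rank}}
The operator $\int_Je^{-it\Delta}|W|^2e^{it\Delta}dt$ is bounded and nonnegative. Let $\Pi$ be its spectral projection for $(\eta^2,\infty)$. Only the rank needs to be estimated.

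For small $\theta>0$, define $p,q$ by $\frac1{2p'}=\frac18+3\theta$ and $\frac1{2q'}=\frac14-2\theta$. These exponents are allowed in Theorem~\ref{thm:FS}. If $\phi_1,\dots,\phi_n$ are orthonormal vectors in the range of $\Pi$, then
\[
n\eta^2\le\int_J\!\int|W|^2\sum_j|e^{it\Delta}\phi_j|^2\lesssim_\theta n^{1-\frac1{2q'}}\|W\|_{L^{2p'}L^{2q'}}^2 .
\]
H\"older's inequality gives $\|W\|_{L^{2p'}L^{2q'}}\le\|W\|_{L^8L^4}^{1-72\theta}\|W\|_{L^4L^4}^{48\theta}\|W\|_{L^\infty L^6}^{24\theta}$. Hence
\[
n\lesssim_\theta\big(\eta^{-1}M^{144\theta}\|W\|_{L^8L^4}^{1-72\theta}\big)^{8/(1-8\theta)},
\]
and we take $\theta$ small in terms of $\epsilon$.\qed

\subsection{Proof of Proposition \ref{prop:square}}
(i) This is the radial square function argument of \cite{DLM}. For $M\le4$ we use the $L^2L^6$ estimate and Bernstein's inequality. For $M>4$ let $h=e^{it\Delta}\widetilde P_Mf$, which is radial. Up to constants and phases, the numbers $Q_kh(x)$ are the Fourier coefficients of the periodization of $\check\psi(x-\cdot)h$. Parseval's identity and Cauchy--Schwarz give
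\[
\sigma_M^2(t,x)\lesssim\int\jb{x-x'}^{-10}|h(t,x')|^2dx' .
\]
The mean of $\jb{x-x'}^{-10}$ over the sphere $|x'|=\rho$ is
\[
\lesssim\jb{\rho}^{-2}\jb{|x|-\rho}^{-7}\lesssim\jb{x}^{-1/2}\jb{\rho}^{-3/2}.
\]
Therefore $\|\sigma_M^2(t)\|_r\lesssim\int\jb{x'}^{-3/2}|h|^2dx'$. By local smoothing \cite{BK}, the time integral of this quantity is $\lesssim M^{-1}\|\widetilde P_Mf\|_2^2$.

(ii) Let $\phi_k$, $k\in\Lambda_M$, be any functions with $\|\phi_k\|_2\le1$ and frequencies in the unit ball around $k$. They split into $27$ orthogonal families. The function $\sum|e^{it\Delta}\phi_k|^2$ has spatial frequencies in $|\xi|\le2$. We apply Bernstein's inequality in $x$, H\"older's inequality in $t$, and Theorem~\ref{thm:FS} with $q$ close to $2$. This gives
\begin{equation}\label{eq:tubes}
\Big\|\sum_{k\in\Lambda_M}|e^{it\Delta}\phi_k|^2\Big\|_{L^1(I;L^r)}\lesssim M^{3(q+1)/(2q)}\le M^{9/4+\epsilon},
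\end{equation}
which implies (ii).

(iii) Since $\|Q_kf\|_2\lesssim\|Q_kf\|_1$, part (ii) covers $t\le1$. Choose $\phi$ with $\widehat\phi\ge0$ supported in a small ball around $0$, so that $|e^{is\Delta}\phi|\gtrsim1$ on $[1,2]\times[0,1]^3$. Apply \eqref{eq:tubes} to $\phi_k=e^{ik\cdot x}\phi(x-x_k)$ and sum over translates of the unit cube. We obtain
\begin{equation}\label{eq:tubes2}
\Big\|\sum_{k\in\Lambda_M}\jb{x-x_k-2sk}^{-10}\Big\|_{L^1([1,2];L^r)}\lesssim M^{9/4+\epsilon},
\end{equation}
uniformly in the points $x_k\in\R^3$.

Let $T\ge1$ and $t\in[T,2T]$. On frequencies near $k$, the propagator is a convolution with a kernel bounded by $CT^{-3/2}\jb{(x-2tk)/T}^{-10}$. Thus
\[
|e^{it\Delta}Q_kf(x)|^2\lesssim M^{-2\alpha}T^{-3}\int\jb{(x-x'-2tk)/T}^{-10}d\mu_k(x'),
\]
where $\mu_k$ is the probability measure proportional to $|Q_kf|$. We rescale $t$ and $x$ by $T$, and average \eqref{eq:tubes2} with respect to $\prod_k\mu_k$. The result is
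\[
\|\sigma_M^2\|_{L^1([T,2T];L^r)}\lesssim T^{-2+3/r}M^{9/4-2\alpha+\epsilon},
\]
which is summable over dyadic $T$.\qed

\section{Evolution norms}\label{sec:norms}

We use the quadratic variation norm of \cite{KoT,HHK}. Let $v:J=[a,b]\to L^2$ be right-continuous, and let $G_v(t)=e^{-it\Delta}v(t)$. Set
\[
[v]_J^2=\sup_{a\le t_0<\dots<t_n\le b}\sum_j\|G_v(t_{j+1})-G_v(t_j)\|_2^2,\qquad\|v\|_{V(J)}=\|v(a)\|_2+[v]_J .
\]
For non-overlapping intervals $J_j\subset J$ we have $\sum_j[v]_{J_j}^2\le[v]_J^2$.

\begin{lemma}\label{lem:V}
On any compact interval $J$,
\begin{gather}
[\D h]_J\lesssim\sup_{\|v\|_{V(J)}\le1}\Big|\int_J\!\int h\bar v\Big|,\label{eq:V1}\\
\|v\|_{L^\infty L^2}+\|v\|_{L^{8/3}L^4}\lesssim\|v\|_{V(J)},\qquad\|Wv\|_{L^2(J)}\lesssim\|W\|_{L^8L^4}\|v\|_{V(J)}.\label{eq:V2}
\end{gather}
If $\|We^{it\Delta}\widetilde P_M\phi\|_{L^2(J)}\le\kappa\|\phi\|_2$ for all $\phi$, then
\begin{equation}\label{eq:V3}
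\|W\widetilde P_Mv\|_{L^2(J)}\lesssim\kappa\log\big(2+\kappa^{-1}\|W\|_{L^8L^4}\big)\|v\|_{V(J)} .
\end{equation}
\end{lemma}

\begin{proof}
For \eqref{eq:V1}, test $h$ against $\sum_j\mathbf 1_{[t_j,t_{j+1})}e^{it\Delta}\phi_j$ with $\sum\|\phi_j\|_2^2\le1$. Such a function has $V$ norm at most $3$.

Now let $\|v\|_V=1$. Let $G_n$ be the step function obtained by stopping each time $G_v$ has moved by $2^{-n}$, and let $G_{-1}=0$. Then $G_n-G_{n-1}$ has $O(4^n)$ steps, each of norm $O(2^{-n})$. The functions $v_n=e^{it\Delta}(G_n-G_{n-1})$ sum to $v$ and satisfy $\|v_n\|_{L^{8/3}L^4}\lesssim2^{-n/4}$. This gives \eqref{eq:V2}. Moreover,
\[
\|W\widetilde P_Mv_n\|_{L^2(J)}\lesssim\min\big(\kappa,2^{-n/4}\|W\|_{L^8L^4}\big),
\]
which gives \eqref{eq:V3}.
\end{proof}

\begin{corollary}\label{cor:gronwall}
Let $v=v_0+\D h\in L^{8/3}([0,T];L^4)$, where $|h|\lesssim|W|^2|v|$ and $\|W\|_{L^8L^4}\le B$. Then $\|v\|_{V([0,T])}\le C(B)\|v_0\|_{V([0,T])}$.
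\end{corollary}

\begin{proof}
By Lemma~\ref{lem:V}, $[\D h]_J$ is finite and is $\lesssim\|W\|_{L^8(J;L^4)}^2\|v\|_{V(J)}$. Divide $[0,T]$ into $O(1+B^8)$ intervals on which this term can be absorbed.
\end{proof}

\section{Multilinear estimates}\label{sec:multi}

The next lemma is the inequality of Planchon and Vega \cite{PV} with forcing terms. It is proved in the appendix. We write points of $\R^3$ as $(s,x')\in\R\times\R^2$.

\begin{lemma}\label{lem:virial}
For $j=1,2$ let $v_j\in C^1([0,T];H^4)$ solve $(i\partial_t+\Delta)v_j=\mu_jF(v_j)+e_j$ with $\mu_j\ge0$. Suppose that $\|v_j\|_{L^\infty L^2}\lesssim1$ and $\|\nabla v_j\|_{L^\infty L^2}\lesssim M$. Then
\[
\int_0^T\!\!\iiint\big|\partial_s\big(v_1(t,s,x')\overline{v_2(t,s,x'')}\big)\big|^2ds\,dx'dx''dt\lesssim M\big(1+\|e_1\|_{L^1L^2}+\|e_2\|_{L^1L^2}\big).
\]
\end{lemma}

In the rest of this section all norms are taken over $[0,T]$.

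\begin{lemma}\label{lem:mor}
Let $g$ be controlled on $[0,T]$. Then
\begin{equation}\label{eq:mor}
\|w\|_{L^4L^4}^4\lesssim L,\qquad\|w\|_{L^8L^4}\lesssim L^{1/2}.
\end{equation}
For $M>L$ and $K\le2^{-10}M$ we also have
\begin{equation}\label{eq:bil}
\|P_{\le K}w\;e^{it\Delta}\widetilde P_M\phi\|_{L^2L^2}\lesssim KM^{-1/2}\|\phi\|_2 .
\end{equation}
\end{lemma}

\begin{proof}
The function $w$ solves the cubic equation with the forcing term $e=F(u)-F(w)$. By \eqref{eq:Z2},
\[
\|e\|_{L^1L^2}\lesssim\|y\|_{L^2L^\infty}\big(\|w\|_{L^4L^4}^2+\|y\|_{L^4L^4}^2\big)\lesssim L^{-1/2}\big(1+\|w\|_{L^4L^4}^2\big).
\]
Apply Lemma~\ref{lem:virial} with $v_1=v_2=w$. For fixed $(t,s)$, the kernel $\partial_s(w(s,x')\overline{w(s,x'')})$ has rank at most two. So its trace $\partial_s\int|w|^2dx'$ is bounded by $\sqrt2$ times its $L^2$ norm. Here $\int|w|^2dx'$ is the Radon transform of $|w|^2$ in the direction of $s$. We average over all directions and use the Plancherel formula for the Radon transform on $\R^3$. This gives
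\[
\|w\|_{L^4L^4}^4\lesssim L+L^{1/2}\|w\|_{L^4L^4}^2 .
\]
The first bound in \eqref{eq:mor} follows, and so does $\|e\|_{L^1L^2}\lesssim1$. The second bound follows from the first and from $\|w\|_4^4\lesssim\|w\|_2\|\nabla w\|_2^3\lesssim L^3$.

For \eqref{eq:bil}, we split $\phi$ into three pieces and permute the coordinates. We may then assume that $\phi=\widetilde P_M\phi$, that $\|\phi\|_2=1$, and that $|\xi_1|\ge M/16$ on the support of $\widehat\phi$. Apply Lemma~\ref{lem:virial} to a translate of $w$ and to $v_2=e^{it\Delta}\phi$. Averaging over the translations against the kernel of $P_{\le K}$, we get
\[
\big\|\partial_s\big(P_{\le K}w(t,s,x')\overline{v_2(t,s,x'')}\big)\big\|_{L^2}\lesssim M^{1/2}.
\]
The product has frequencies $\gtrsim M$ in $s$, so its own $L^2$ norm is $\lesssim M^{-1/2}$. Bernstein's inequality bounds the $L^\infty_{x'}$ norm of $P_{\le K}w$ by $CK$ times its $L^2_{x'}$ norm, and \eqref{eq:bil} follows.
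\end{proof}

By a \emph{partial solution} we mean a function $U=w+\sum_{K\in\mathcal S}z_K$, where $g$ is controlled on $[0,T]$ and $\mathcal S\subset\{K>L\}$. Examples are $u$, $w_M$, and $u-z_M$.

\begin{proposition}\label{prop:tri}
Let $M>L$, and let $\zeta$ have spatial frequencies in $M/4\le|\xi|\le2M$. Let $U_1,U_2$ be partial solutions, possibly for different sequences $g$. Then
\begin{equation}\label{eq:quad}
\Big|\int_0^T\!\!\int\zeta U_1U_2v\Big|\lesssim LM^{\delta-1/2}\|\zeta\|_{L^2L^\infty}\|v\|_V .
\end{equation}
In particular,
\begin{equation}\label{eq:tri}
\big[\D(U_1U_2\nabla^jz_M)\big]_{[0,T]}\lesssim LM^{j-1-2\delta},\qquad j=0,1,2 .
\end{equation}
Any factor may be replaced by its complex conjugate.
\end{proposition}

\begin{proof}
Let $\|v\|_V=1$ and $M'=2^{-10}M$. Split $U=U^{\rm lo}+U^{\rm hi}$, where $U^{\rm lo}$ consists of $P_{\le M'}w$ and the terms $z_K$ with $K\le M'$. Write
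\[
U_1U_2=U_1^{\rm hi}U_2+U_1^{\rm lo}U_2^{\rm hi}+U_1^{\rm lo}U_2^{\rm lo}.
\]

If $W$ is $U_2$ or $U_1^{\rm lo}$, then $\|W\|_{L^\infty L^2}\lesssim1$ and $\|W\|_{L^8L^4}\lesssim L^{1/2}$. Therefore
\begin{align*}
\|U^{\rm hi}Wv\|_{L^2L^1}&\lesssim\sum_{K>M'}\|z_K\|_{L^2L^\infty}+\|P_{>M'}w\|_{L^\infty L^2}\|Wv\|_{L^2L^2}\\
&\lesssim M^{-1/2}+L^{3/2}M^{-1}\lesssim LM^{-1/2}.
\end{align*}

In the term with $U_1^{\rm lo}U_2^{\rm lo}$ we may replace $v$ by $\widetilde P_Mv$. By \eqref{eq:Z3} and \eqref{eq:V3},
\[
\sum_{K\le M'}\|z_K\widetilde P_Mv\|_{L^2L^2}\lesssim M^{\delta-1/2}.
\]
Placing the other factor in $L^\infty L^2$, this handles the products that contain some $z_K$. Let $w^1,w^2$ be the functions $w$ in $U_1,U_2$. What remains is
\[
P_{\le M'}w^1\,P_{\le M'}w^2=\sum_{K\le M'}\big(P_Kw^1\,P_{\le K}w^2+P_{\le K/2}w^1\,P_Kw^2\big).
\]
We have $\|P_Kw^j\|_{L^\infty L^2}\lesssim L/K$. By \eqref{eq:bil} and \eqref{eq:V3}, we also have $\|P_{\le K}w^j\,\widetilde P_Mv\|_{L^2L^2}\lesssim KM^{-1/2}\log M$. Summing over $K$ proves \eqref{eq:quad}.

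Finally, \eqref{eq:tri} follows from \eqref{eq:quad}, \eqref{eq:V1}, \eqref{eq:Z2}, and \eqref{eq:delta}.
\end{proof}

We also need to know that the nonlinear interaction takes place in a deterministic region of polynomial size. The proof is in the appendix.

\begin{lemma}\label{lem:tight}
Let $L$ be large and $M>L$. There is a union $\Gamma\subset\R^3$ of at most $M^{401}$ unit cubes, depending only on $f$ and $M$, with the following property. If $g$ is controlled on $[0,T]$ and $T\le L^8$, then
\[
\big\|e^{is\Delta}\big(G_u(t)-u(0)\big)\big\|_{L^3(\Gamma^c)}\le M^{-1}\qquad\text{for all }s,t\in[0,T].
\]
\end{lemma}

\section{Probabilistic estimates}\label{sec:prob}

\begin{proposition}\label{prop:regular}
Under the assumptions of Theorem~\ref{thm:crit}, almost every $g$ is $R$-regular for some $R$.
\end{proposition}

\begin{proof}
The bound on $|g_k|$ follows from \eqref{eq:tail} and the Borel--Cantelli lemma, and \eqref{eq:Z2} is assumed.

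We have $\E\|z_M(0)\|_2^2\lesssim M^{-2S}$. For $\frac{10}3\le p<\infty$, the Strichartz and Bernstein inequalities give $\|\sigma_M\|_{L^pL^p}\lesssim M^{-S}$. The time frequencies of $z_M$ are $O(M^2)$. So Bernstein's inequality in $(t,x)$ and \eqref{eq:tail} give $\E\|z_M\|_{L^\infty L^\infty}\lesssim_pM^{5/p-S}$. For large $p$, these bounds are summable after multiplication by the powers of $M$ needed in \eqref{eq:Z1}, since $\delta<S$.

For $|k|\le2^{-10}M$, the bilinear Strichartz estimate \cite{Bou98,CKSTT08} and Galilean invariance give
\[
\|e^{it\Delta}Q_kf\;e^{it\Delta}\widetilde P_M\phi\|_{L^2L^2}\lesssim M^{-1/2}\|Q_kf\|_2\|\phi\|_2 .
\]
Hence $\|\sigma_K\,e^{it\Delta}\widetilde P_M\phi\|_{L^2L^2}\lesssim M^{-1/2}\|\phi\|_2$. Let $h_{K,M}$ be the restriction of $|z_K|$ to the set where $|z_K|>M^{\delta/2}\sigma_K$. Applying \eqref{eq:tail} at each point, we find
\[
\E\|h_{K,M}\|_{L^5L^5}^5\lesssim M^{-20}\|\sigma_K\|_{L^5L^5}^5\lesssim M^{-20}.
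\]
Thus $\sup_{K\le M}M\|h_{K,M}\|_{L^5L^5}$ is almost surely finite. Since $|z_K|\le M^{\delta/2}\sigma_K+h_{K,M}$, the $L^{10/3}L^{10/3}$ estimate now gives \eqref{eq:Z3}.
\end{proof}

\begin{proposition}\label{prop:cases}
In cases {\rm(a)}, {\rm(b)}, and {\rm(c)} of Theorem~\ref{thm:main}, the assumptions of Theorem~\ref{thm:crit} hold with $I=[0,\infty)$. In case {\rm(d)} they hold for every bounded $I$.
\end{proposition}

\begin{proof}
Bernstein's inequality from $L^{2r}$ to $L^\infty$ and \eqref{eq:tail} give
\[
\E\|z_M\|_{L^2(I;L^\infty)}^2\lesssim_rM^{3/r}\|\sigma_M^2\|_{L^1(I;L^r)} .
\]
We apply Proposition~\ref{prop:square} with $r$ large. For radial $f\in H^S$, the second condition in \eqref{eq:hyp} then holds for every $\beta<\frac12+S$. In cases (c) and (d) it holds for every $\beta<\alpha-\frac98$.

In cases (a), (c), and (d) we have $f\in H^S$ for $0<S<\alpha-\frac32$. So some $\beta\in(\frac12,1)$ is allowed, and $\alpha+\beta>2$. In case (b), radial symmetry gives $\|Q_kf\|_2\lesssim\jb{k}^{-1-S}$. We take $\alpha=1+S$ and $\beta=\frac34$.
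\end{proof}

\section{Encoding scheme}\label{sec:code}

This section is deterministic. Recall that $G_U(t)=e^{-it\Delta}U(t)$.

\begin{proposition}[Entropy bound]\label{prop:entropy}
Fix $\delta\in(0,1)$ and $C_0\ge1$, and let $M$ be large in terms of these. Let $1\le L\le M$, $M^{-2}\le\nu\le1$, and $T\le M^{C_0}$. Let $U_0\in L^2$, and let $\Gamma$ be a union of at most $M^{C_0}$ unit cubes.

Let $\mathcal K$ be a family of functions $U=e^{it\Delta}U_0+\D(F(U)+e_U)$ on $[0,T]$ such that
\begin{gather}
\|U\|_{L^4L^4}^4+\|U\|_{L^\infty L^4}^2+\|U\|_{L^\infty L^6}+\|G_U-U_0\|_{L^\infty H^1}\le C_0L,\label{eq:E1}\\
[\D e_U]_{[0,T]}\le\nu,\qquad\|e_U\|_{L^\infty L^2}\le C_0L,\label{eq:E2}\\
\|e^{is\Delta}(G_U(t)-U_0)\|_{L^3(\Gamma^c)}\le M^{-1}\qquad\text{for }s,t\in[0,T].\label{eq:E3}
\end{gather}
Then $\mathcal K$ can be partitioned into at most $\exp(M^\delta L^3)$ classes such that $\|U-U'\|_{V([0,T])}\le M^\delta\nu$ whenever $U,U'$ lie in the same class.
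\end{proposition}

We attach a finite word to each $U\in\mathcal K$, and we write this word in stages. At any stage, the \emph{current class} of $U$ is the set of members of $\mathcal K$ whose word so far is the same. Every choice below is made once for each current class, so it is shared by all members of that class. At the end we bound the diameter of the classes and the length of the words.

Set $\eta=M^{-\delta/20}$ and $\tau=M^{-10}$. We write $X\lessapprox Y$ for $X\le C(\log M)^CY$, where $C$ depends only on $\delta$ and $C_0$. We use a standard greedy approximation lemma; compare \cite{Jon}.

\begin{lemma}\label{lem:greedy}
Let $\mathscr D$ be a set of unit vectors in a Hilbert space, let $x$ be a vector, and let $\theta>0$. There is a sum $x'$ of at most $\|x\|^2/\theta^2$ terms $i^j\theta\varphi$, with $j\in\{0,1,2,3\}$ and $\varphi\in\mathscr D$, such that $|\jb{x-x',\varphi}|\le2\theta$ for all $\varphi\in\mathscr D$.
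\end{lemma}

\begin{proof}
If $|\jb{x,\varphi}|>2\theta$, then $\|x-i^j\theta\varphi\|^2\le\|x\|^2-\theta^2$ for some $j$. Repeat this as long as possible.
\end{proof}

\subsection{Steps and blocks}
For $U\in\mathcal K$ consider the superadditive function of intervals
\[
\mathfrak c(J)=\eta^{-8}L^{8/5}\int_J\|U\|_4^{24/5}dt+\eta^{-4}L^2[\D e_U]_J^2 .
\]
By \eqref{eq:E1}, $\int_0^T\|U\|_4^{24/5}\lesssim L^{7/5}$. Hence $\mathfrak c([0,T])\lesssim\eta^{-8}L^3$.

Divide $[0,T]$ into $\lceil M^{10}T\rceil$ equal cells. Each cell has $\mathfrak c\le1$, by \eqref{eq:E1} and \eqref{eq:E2}. From left to right, merge the cells into maximal intervals with $\mathfrak c\le1$, which we call \emph{steps}. The union of two consecutive steps has $\mathfrak c>1$. After appending degenerate steps, we may therefore assume that their number is
\[
2^m\lesssim\eta^{-8}L^3\le M^4 .
\]
The word of $U$ begins with the endpoints of the steps.

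On a step $J$ we have $\|F(U)\|_{L^{8/5}L^{4/3}}\le\eta^5/L$ and $[\D e_U]_J\le\eta^2/L$. Thus $[U]_J\lesssim\eta^2/L$. Let $a_J$ be the left endpoint of $J$. Using \eqref{eq:E1} and $\|h\|_3^2\lesssim\|h\|_2\|\nabla h\|_2$, we obtain
\begin{equation}\label{eq:step}
\|U\|_{L^8(J;L^4)}\lesssim\eta,\qquad\|U-e^{it\Delta}G_U(a_J)\|_{L^\infty(J;L^3)}\lesssim\eta .
\end{equation}

We arrange the steps as the leaves of a complete binary tree. Its nodes are called \emph{blocks}, and inclusion of blocks refers to this tree. A block $B$ is an interval $[a_B,b_B]$ made of $|B|$ consecutive steps. We order the blocks by their last step and then by size, and we denote this order by $\preceq$. Thus every block comes after its sub-blocks.

If $A$ is a left child, let $A^+$ be its right sibling. Set
\[
d_B(U)=G_U(b_B)-G_U(a_B),\qquad\mathcal P(B)=\{A\text{ a left child}:B\subset A^+\}.
\]
The set $\mathcal P(B)$ has at most $m$ elements, all of them precede $B$, and
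\begin{equation}\label{eq:past}
G_U(a_B)=U_0+\sum_{A\in\mathcal P(B)}d_A(U).
\end{equation}
Finally, define the seminorms
\[
|\phi|_{U,B}^2=\|Ue^{it\Delta}\phi\|_{L^2(B)}^2+\eta^2\|e^{it\Delta}\phi\|_{L^2(B;L^6)}^2 .
\]
Their squares are additive in $B$.

\subsection{Construction of the words}
We go through the blocks in order. For each block $B$ we perform three stages. The second stage defines a vector $x_B(U)$, so $x_A(U)$ is already available for $A\in\mathcal P(B)$.

\medskip
\emph{Stage 1.} Choose $U_B$ in the current class. Let $\Pi_B$ be the projection given by Proposition~\ref{prop:rank} for $W=U_B$ on $B$. By \eqref{eq:step},
\begin{equation}\label{eq:rankB}
\operatorname{rank}\Pi_B\le\eta^{-9}|B| .
\end{equation}
Record the coordinates of $d_B(U)$ along an orthonormal basis of the range of $\Pi_B$.

For $A\in\mathcal P(B)$, let $\Pi_{A,B}$ be the orthogonal projection onto the sum of the ranges of all $\Pi_{B'}$ with $B'\subset A^+$ and $B'\preceq B$. For fixed $A$ these spaces increase with $B$. Extend the orthonormal basis chosen for the previous space, which adds at most $\operatorname{rank}\Pi_B$ vectors. Record the coordinates of $d_A(U)$ along the new vectors. All coordinates are rounded to $M^{-100}(\Z+i\Z)$.

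\medskip
\emph{Stage 2.} For $U$ in the current class set
\[
E_B(U)=\sum_{A\in\mathcal P(B)}(1-\Pi_{A,B})x_A(U),\qquad q_B(U)=\eta|E_B(U)|_{U,B}+[\D e_U]_B+\tau .
\]
Choose $U_B^*$ in the class so that $q_B(U_B^*)$ is at most twice the infimum of $q_B$ over the class. Set
\[
x_B(U)=d_B(U)-d_B(U_B^*).
\]
Record the smallest $\rho_B\in2^\Z$ with $\rho_B\ge\max(\|x_B(U)\|_2,\tau)$.

\medskip
\emph{Stage 3.} For each dyadic $\lambda\le M^3$ put $\mu_\lambda=\rho_BL/\lambda$. Since $\|x_B\|_{H^1}\lesssim L$, we have $\|P_\lambda x_B\|_2^2\lesssim\mu_\lambda\lesssim L^2$. Let $\mathscr D_\lambda$ consist of the unit vectors whose Fourier transforms are proportional to
\[
\mathbf 1_{|\xi|\le2\lambda}\,e^{is|\xi|^2-ix\cdot\xi},
\]
where $(s,x)$ runs through a fixed $M^{-20}$-net of $[0,T]\times\Gamma$ with $M^{O(1)}$ points. Apply Lemma~\ref{lem:greedy} to $P_\lambda x_B(U)$ with $\theta=\eta^3\mu_\lambda^{-1}\lambda^{-3/2}$, and record the terms. Their number is
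\begin{equation}\label{eq:cost}
\lesssim\eta^{-6}\mu_\lambda^3\lambda^3=\eta^{-6}\rho_B^3L^3 .
\end{equation}

\medskip
The purpose of Stage 3 is to make the projection $\Pi_B$ valid for the whole class.

\begin{lemma}\label{lem:close}
If the words of $U$ and $U'$ agree for all blocks preceding $B$, then
\begin{equation}\label{eq:L3}
\|U-U'\|_{L^\infty(B;L^3)}\lessapprox\eta .
\end{equation}
Consequently, for every $U$ and every $B$,
\begin{equation}\label{eq:perp}
|\phi|_{U,B}\lessapprox\eta\|\phi\|_2\qquad\text{if }\Pi_B\phi=0 .
\end{equation}
\end{lemma}

\begin{proof}
Let $A$ precede $B$, and let $h=d_A(U)-d_A(U')=x_A(U)-x_A(U')$. By Stage 3 for $A$,
\[
|e^{is\Delta}P_\lambda h(x)|\lesssim\lambda^{3/2}\theta=\eta^3/\mu_\lambda
\]
on the net. The derivatives of $e^{is\Delta}P_\lambda h$ in $(s,x)$ are $O(\lambda^{7/2}L)=O(M^{12})$. So the same bound holds on all of $[0,T]\times\Gamma$. Since $\|P_\lambda h\|_2^2\lesssim\mu_\lambda$, we get $\|e^{is\Delta}P_\lambda h\|_{L^3(\Gamma)}\lesssim\eta$.

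Frequencies above $M^3$ contribute $O(LM^{-3/2})$ to the $L^3$ norm, by Sobolev embedding. On $\Gamma^c$ we use \eqref{eq:E3}. Altogether, $\|e^{is\Delta}h\|_3\lessapprox\eta$ for $s\in[0,T]$.

If $J\subset B$ is a step, then every $A\in\mathcal P(J)$ precedes $B$. Hence \eqref{eq:L3} follows from \eqref{eq:past} and \eqref{eq:step}. To obtain \eqref{eq:perp}, take $U'=U_B$ and use the $L^2L^6$ estimate.
\end{proof}

\subsection{The diameter of a class}

\begin{lemma}\label{lem:pair}
Suppose that the words of $U$ and $U'$ agree up to and including Stage 1 for $B$. Then
\[
[U-U']_B\lessapprox q_B(U)+q_B(U').
\]
\end{lemma}

\begin{proof}
Let $r=U-U'$ and $W=|U|+|U'|$, so that $|F(U)-F(U')|\lesssim W^2|r|$. Write $\nu_A=[\D e_U]_A+[\D e_{U'}]_A$. Every vector $\Pi_Ad_A(r)$ or $\Pi_{A,B'}d_A(r)$ whose coordinates have been recorded has norm at most $M^{-90}$. There are $O(M^4)$ blocks and $\|W\|_{L^8L^4}\lesssim M$. So all rounding errors below are bounded by $\tau$.

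We first claim that
\begin{equation}\label{eq:P1}
[r]_B\lessapprox\eta\|Wr\|_{L^2(B)}+\nu_B+\tau .
\end{equation}
Let $A\subset B$ be a block. We pair the Duhamel formula for $d_A(r)$ with a unit vector in the kernel of $\Pi_A$, and we use \eqref{eq:perp} for both $U$ and $U'$. This gives
\[
\|d_A(r)\|_2\lessapprox\eta\|Wr\|_{L^2(A)}+\nu_A+M^{-90}.
\]
For a step $J$, Lemma~\ref{lem:V} and \eqref{eq:step} give $[r]_J\lesssim\eta\|Wr\|_{L^2(J)}+\nu_J$. Any subinterval of $B$ is a union of at most two blocks of each size and at most two parts of steps. Therefore
\[
[r]_B^2\lessapprox\sum_{A\subset B}\|d_A(r)\|_2^2+\sum_{\text{steps }J\subset B}[r]_J^2 .
\]
Blocks of the same size do not overlap, so \eqref{eq:P1} follows.

Next, for $t$ in a step $J\subset B$ we have
\[
G_r(t)-G_r(a_B)=\big(G_r(t)-G_r(a_J)\big)+\sum_{A\in\mathcal P(J),\,A\subset B}d_A(r).
\]
For the first term we use \eqref{eq:V2} and \eqref{eq:step}. The term $d_A(r)$ appears exactly when $t\in A^+$, and $\|\Pi_{A^+}d_A(r)\|_2\le M^{-90}$. So \eqref{eq:perp} applies to it on $A^+$. We obtain
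\begin{equation}\label{eq:P2}
\begin{aligned}
\big\|W\big(r-e^{it\Delta}G_r(a_B)\big)\big\|_{L^2(B)}^2
&\lessapprox\eta^2\sum_{\text{steps }J\subset B}[r]_J^2+\eta^2\sum_{A\subset B}\|d_A(r)\|_2^2+\tau^2\\
&\lessapprox\eta^2[r]_B^2+\tau^2 .
\end{aligned}
\end{equation}

Insert \eqref{eq:P2} into \eqref{eq:P1}. The quantity $[r]_B$ is finite and $\eta$ is a negative power of $M$, so we can absorb it on the left:
\[
[r]_B\lessapprox\eta\|We^{it\Delta}G_r(a_B)\|_{L^2(B)}+\nu_B+\tau .
\]
By \eqref{eq:past} and Stage 1, $G_r(a_B)$ equals $E_B(U)-E_B(U')$ up to an error of norm at most $mM^{-90}$. By \eqref{eq:L3},
\[
\|We^{it\Delta}\phi\|_{L^2(B)}\lessapprox\min\big(|\phi|_{U,B},|\phi|_{U',B}\big).
\]
The lemma follows.
\end{proof}

\subsection{The length of the words}
The cost \eqref{eq:cost} is acceptable only if the numbers $\rho_B$ are square summable. This is the reason for the nested projections $\Pi_{A,B}$ and for the choice of $U_B^*$.

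\begin{lemma}\label{lem:sum}
For every $U\in\mathcal K$ we have $\sum_B\rho_B^2\lessapprox\nu^2$.
\end{lemma}

\begin{proof}
Apply Lemma~\ref{lem:pair} with $U'=U_B^*$. Since $q_B(U_B^*)\le2q_B(U)$, we get $\rho_B\lessapprox q_B(U)$. Hence
\begin{equation}\label{eq:sum}
\sum_B\rho_B^2\lessapprox\nu^2+\eta^2\sum_A\sum_{B\subset A^+}\big|(1-\Pi_{A,B})x_A\big|_{U,B}^2 ,
\end{equation}
where $A$ runs over the left children.

Fix $A$, and write $\xi_B=(1-\Pi_{A,B})x_A$ for $B\subset A^+$. Put $\upsilon_{A^+}=\xi_{A^+}$. For $B\subsetneq A^+$ put $\upsilon_B=\xi_B-\xi_{\widehat B}$, where $\widehat B$ is the parent of $B$. Then
\[
\xi_B=\sum_{B\subset B'\subset A^+}\upsilon_{B'},\qquad\Pi_{B'}\upsilon_{B'}=0 .
\]
By Cauchy--Schwarz, additivity in $B$, and \eqref{eq:perp},
\[
\sum_{B\subset A^+}|\xi_B|_{U,B}^2\le(m+1)^2\sum_{B'\subset A^+}|\upsilon_{B'}|_{U,B'}^2\lessapprox\eta^2\sum_{B'\subset A^+}\|\upsilon_{B'}\|_2^2 .
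\]
For $B\subsetneq A^+$ we have $\upsilon_B=(\Pi_{A,\widehat B}-\Pi_{A,B})x_A$, and the projections increase with respect to $\preceq$. So for the left children of a given size, the $\upsilon_B$ are projections of $x_A$ onto mutually orthogonal subspaces. The same holds for the right children. The last sum is therefore $\lessapprox\|x_A\|_2^2\le\rho_A^2$.

It follows that the double sum in \eqref{eq:sum} contributes $\lessapprox\eta^4\sum_A\rho_A^2$, which can be absorbed.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:entropy}]
Partition $\mathcal K$ according to the complete words. For $B=[0,T]$ the set $\mathcal P(B)$ is empty, so $q_B\le\nu+\tau$. Lemma~\ref{lem:pair} then shows that each class has diameter $\lessapprox\nu$.

The words use an alphabet of $M^{O(1)}$ letters, including a separator. By \eqref{eq:rankB}, \eqref{eq:cost}, and Lemma~\ref{lem:sum}, their length is
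\[
\lessapprox2^m+\sum_B\eta^{-9}|B|+\eta^{-6}L^3\sum_B\rho_B^3\lessapprox\eta^{-17}L^3 .
\]
For large $M$ there are thus at most $\exp(\eta^{-20}L^3)=\exp(M^\delta L^3)$ words.
\end{proof}

\section{Proof of Theorem \ref{thm:main}}\label{sec:proof}

We work under the assumptions of Theorem~\ref{thm:crit}. As in \cite{KMV}, we use the modified energy
\[
H(t)=\tfrac12\|\nabla w(t)\|_2^2+\tfrac14\|u(t)\|_4^4 .
\]

\begin{proposition}\label{prop:energy}
Fix $R$, let $L$ be sufficiently large, and let $I_L=I\cap[0,L^8]$. For every $N$, the following holds outside an event of probability at most $1/L$. If $g^N$ is $R$-regular, then the solution associated with $g^N$ satisfies $H\le L^2$ on $I_L$.
\end{proposition}

\begin{proof}
We write $g$ for $g^N$ and assume that it is $R$-regular. Then $H(0)\lesssim L^{2-2\delta}$. Let $T(g)$ be the largest $T\in I_L$ such that $H\le L^2$ on $[0,T]$. On $[0,T(g)]$ the sequence $g$ is controlled. It suffices to prove that $H\lesssim L^{2-\delta}$ on this interval, outside the exceptional event.

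\medskip
\textbf{The energy identity.}
Since $i\partial_tw=-\Delta w+F(u)$, we have $H'=\re\int F(u)\partial_t\bar y$. This is the derivative of $\frac14\int|w+y|^4$ when only $y$ is differentiated. Define $\mathcal N$ by
\[
\tfrac14|a+b|^4=\tfrac14|a|^4+\re\big(F(a)\bar b\big)+\mathcal N(a,b).
\]
The differential of $\mathcal N$ with respect to $a$ is $c\mapsto\re(F_2(a,b)\bar c)$, where
\[
F_2(a,b)=2a|b|^2+\bar ab^2+|b|^2b .
\]
Since $w_{2M}=w_M+z_M$, we have the finite telescoping sum
\[
\tfrac14|u|^4=\tfrac14|w|^4+\sum_{M>L}\Big(\re\big(F(w_M)\overline{z_M}\big)+\mathcal N(w_M,z_M)\Big).
\]
In the terms with $\mathcal N$ we integrate by parts in time, a device used for wave equations in \cite{OP}. With $y_M=\sum_{L<K<M}z_K$, this gives
\[
H(t)=H(0)+\sum_{M>L}\big(\Lin_M[w_M](t)+\mathcal Q_M(t)\big),
\]
where
\begin{align*}
\Lin_M[W](t)&=\re\int_0^t\!\!\int\Big(F(W)\,\partial_t\overline{z_M}+\big(F'(W)\partial_ty_M\big)\overline{z_M}\Big),\\
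\mathcal Q_M(t)&=\Big[\int\mathcal N(w_M,z_M)\Big]_0^t-\re\int_0^t\!\!\int F_2(w_M,z_M)\,\partial_t\bar w .
\end{align*}

\medskip
\textbf{Pathwise bounds.}
Let $t\le T(g)$. The boundary term in $\mathcal Q_M$ is $O(M^{-2\delta})$, by \eqref{eq:Z1} and \eqref{eq:basic}. In the other term we substitute $\partial_tw=i\Delta w-iF(u)$ and integrate by parts in $x$. By \eqref{eq:Z1}, \eqref{eq:Z2}, \eqref{eq:basic}, and \eqref{eq:mor},
\[
\|\nabla F_2(w_M,z_M)\|_{L^1L^2}\lesssim M^{1-2\beta},\qquad\iint|F_2(w_M,z_M)|\,|u|^3\lesssim LM^{-2\delta}.
\]
Hence
\begin{equation}\label{eq:Q}
|\mathcal Q_M(t)|\lesssim LM^{-2\delta}.
\end{equation}

In the first term of $\Lin_M$ we use $\partial_tz_M=i\Delta z_M$ and integrate by parts once. We have
\begin{align*}
\|\nabla F(w_M)\|_{L^2L^1}&\lesssim\|w_M\|_{L^4L^4}^2\|\nabla w\|_{L^\infty L^2}+\|w_M\|_{L^\infty L^2}^2\|\nabla y_M\|_{L^2L^\infty}\\
&\lesssim L^{3/2}+M^{1-\beta}.
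\end{align*}
In the second term we use $\|\partial_ty_M\|_{L^2L^\infty}\lesssim M^{2-\beta}$. Together these give
\begin{equation}\label{eq:direct}
|\Lin_M[w_M](t)|\lesssim M^{1-\beta}L^{3/2}+M^{2-2\beta}.
\end{equation}

\medskip
\textbf{The probabilistic bound.}
We show that, outside an event of probability at most $1/L$,
\begin{equation}\label{eq:prob}
|\Lin_M[w_M](t)|\lesssim M^{1-\alpha+\delta}L^{5/2}+L^2M^{-\delta}\qquad\text{for all }M>L,\ t\le T(g).
\end{equation}
Placing every factor in $L^4_x$, we see that $\Lin_M[w_M]$ has Lipschitz constant $O(L^{3/2}M^2)$ on $[0,T(g)]$. So it suffices to consider the $O(M^{13})$ times $t\in I_L\cap M^{-5}\Z$.

Fix $M$ and such a time $t$, and freeze the variables $g_k$ with $k\notin\Lambda_M$. Then $y_M$ and $U_0=u(0)-z_M(0)$ are fixed. Let $\mathcal G$ be the set of values of $(g_k)_{k\in\Lambda_M}$ for which $g$ is $R$-regular and $T(g)\ge t$. To each element of $\mathcal G$ we associate
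\[
U=u-z_M,\qquad e_U=F(u)-F(U)\qquad\text{on }[0,t].
\]
This family satisfies the assumptions of Proposition~\ref{prop:entropy} with $\nu=LM^{-1-\delta}$:
\begin{itemize}
\item \eqref{eq:E1} follows from \eqref{eq:mor} and $H\le L^2$.
\item $e_U$ is a sum of products of $z_M$ with two partial solutions, up to conjugation. So $[\D e_U]\lesssim LM^{-1-2\delta}$ by \eqref{eq:tri}, and $\|e_U\|_2\lesssim\|u\|_4^2+1\lesssim L$. This gives \eqref{eq:E2}.
\item \eqref{eq:E3} is Lemma~\ref{lem:tight}, because $G_U-U_0=G_u-u(0)$.
\end{itemize}
Choose one representative $g^*$ in each of the resulting classes, and mark the associated functions with a star. The representatives depend only on the frozen variables.

If $g$ is in the class of $g^*$, then $r=w_M-w_M^*=U-U^*$ satisfies $\|r\|_V\le L/M$. For the first term of $\Lin_M$ we apply \eqref{eq:quad} with $\zeta=\Delta z_M$ and $v=r$. For the second term we use H\"older's inequality with $r\in L^\infty L^2$. This gives
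\begin{equation}\label{eq:lip}
\big|\Lin_M[w_M](t)-\Lin_M[w_M^*](t)\big|\lesssim\big(LM^{\delta+3/2-\beta}+M^{2-2\beta}\big)\frac LM\lesssim L^2M^{-\delta}.
\end{equation}
Here $\Lin_M[w_M^*]$ is formed with the wave $z_M$ of $g$, not that of $g^*$. Thus
\[
\Lin_M[w_M^*](t)=\re\sum_{k\in\Lambda_M}\overline{g_k}\int h^*\,\overline{Q_kf}\,dx,
\]
where
\[
h^*=\widetilde P_M\int_0^te^{-is\Delta}\big(-i\Delta F(w_M^*)+F'(w_M^*)\partial_sy_M\big)\,ds .
\]

To bound $h^*$, note that
\[
\D F(w_M^*)=w^*-e^{it\Delta}w^*(0)-\sum_{K\ge M}\D\big(F(w_{2K}^*)-F(w_K^*)\big).
\]
The energy bound and \eqref{eq:tri} give $\|\widetilde P_M\D F(w_M^*)(t)\|_2\lesssim L/M$. By \eqref{eq:tri} with $j=2$, the term containing $y_M$ has norm $\lesssim\sum_{L<K<M}LK^{1-2\delta}$. Hence $\|h^*\|_2\lesssim LM$. The Fourier supports of the $Q_kf$ have bounded overlap, so \eqref{eq:hyp} gives
\[
\Big(\sum_{k\in\Lambda_M}\Big|\int h^*\,\overline{Q_kf}\,dx\Big|^2\Big)^{1/2}\lesssim M^{-\alpha}\|h^*\|_2\lesssim M^{1-\alpha}L .
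\]

We apply \eqref{eq:tail} with $\gamma=M^\delta L^{3/2}$ to every representative. Outside a set of conditional probability at most
\[
4\exp\big(M^\delta L^3-c_0M^{2\delta}L^3\big),
\]
all of them satisfy $|\Lin_M[w_M^*](t)|\lesssim M^{1-\alpha+\delta}L^{5/2}$. With \eqref{eq:lip}, this proves \eqref{eq:prob} for the given $M$ and $t$.

The failure of \eqref{eq:prob} at $(M,t)$ is a Borel event, and we have bounded the probability of each of its sections. So Fubini's theorem applies, with no need to choose the representatives measurably. The sum of the probabilities over $t$ and $M>L$ is at most $1/L$ for large $L$.

\medskip
\textbf{Conclusion.}
If $M^{1-\beta+\delta}\le L^{1/2}$, then \eqref{eq:direct} is $O(L^2M^{-\delta})$. Otherwise, by \eqref{eq:delta},
\[
M^{1-\alpha+\delta}L^{5/2}\le L^2M^{2-\alpha-\beta+2\delta}\le L^2M^{-\delta},
\]
and we use \eqref{eq:prob}. Adding \eqref{eq:Q} and summing over $M>L$ gives $H\lesssim L^{2-\delta}$ on $[0,T(g)]$.
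\end{proof}

\begin{lemma}\label{lem:persist}
Let $g$ be finitely supported and $R$-regular, and suppose that $\|u\|_{L^8(I;L^4)}\le B$. Then $[u]_{[0,T]}+[\nabla u]_{[0,T]}\le C(R,B)$ for all $T\in I$.
\end{lemma}

\begin{proof}
The bound on $[u]$ follows from Corollary~\ref{cor:gronwall}. For the gradient, take $L$ large in terms of $R$ and $B$, and suppose that $g$ is controlled on $[0,T]$. We have
\[
\nabla w=e^{it\Delta}\nabla w(0)+\D\big(F'(u)\nabla y\big)+\D\big(F'(u)\nabla w\big).
\]
By \eqref{eq:basic} and \eqref{eq:tri}, the first two terms have $V$ norm $O(L^{1-\delta})$. Corollary~\ref{cor:gronwall} gives $\|\nabla w\|_V\le C(R,B)L^{1-\delta}\le L$. By continuity, $g$ is controlled on every $[0,T]\subset I$. Finally, $[\nabla u]=[\nabla w]$ because $y$ is a free wave.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:crit}]
Let $u^N$ be the solution associated with $g^N$. We claim that for every $\epsilon>0$ there is $B$ such that
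\begin{equation}\label{eq:tightN}
\PP\big(\|u^N\|_{L^8(I;L^4)}>B\big)\le\epsilon\qquad\text{for all }N .
\end{equation}
Choose $R$ by Proposition~\ref{prop:regular}, and then choose $L$ large. Let $\phi(t)=\|u^N(t)\|_4$. By Proposition~\ref{prop:energy} and \eqref{eq:mor}, with probability at least $1-\epsilon/2$,
\[
\int_{I_L}\phi^4\lesssim L,\qquad\int_{I_L}\phi^8\lesssim L^3 .
\]
This proves the claim if $I$ is bounded.

Let $I=[0,\infty)$. By pigeonholing, there is an interval $[t_0,t_1]\subset[L^8/2,L^8]$ of length $L^3$ with $\int_{t_0}^{t_1}\phi^8\lesssim L^{-2}$. As in \cite{CW}, the dispersive estimate gives
\[
\phi(t)\le\sum_M\|z_M(t)\|_4+C\int_0^t(t-s)^{-3/4}\phi(s)^3ds .
\]
For $t\ge t_1$, H\"older's inequality bounds the integral over $[0,t_0]$ by $C(t-t_0)^{-1/2}L^{3/4}$. This function has norm $O(L^{-3/8})$ in $L^8(t_1,\infty)$. To the rest of the integral we apply the Hardy--Littlewood--Sobolev inequality from $L^{8/3}$ to $L^8$. We get
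\[
\|\phi\|_{L^8(t_1,t)}\le Z_L+CL^{-3/8}+C\|\phi\|_{L^8(t_1,t)}^3,\qquad Z_L=\sum_M\|z_M\|_{L^8([L^8/2,\infty);L^4)} .
\]
The variable $Z_L$ does not depend on $N$, and it tends to zero almost surely as $L\to\infty$. For large $L$ it is therefore smaller than any given constant with probability at least $1-\epsilon/2$. A continuity argument then gives $\|\phi\|_{L^8(t_1,\infty)}\le1$. This proves \eqref{eq:tightN}.

By \eqref{eq:tightN} and Fatou's lemma, almost surely a subsequence of $u^N$ is bounded in $L^8(I;L^4)$. The initial data converge in $L^2$. By Corollary~\ref{cor:gronwall}, the subsequence converges in $L^\infty L^2\cap L^{8/3}L^4$. Its limit $u$ is a solution in $C(I;L^2)\cap L^8(I;L^4)$. The same corollary gives uniqueness in this class.

By Lemma~\ref{lem:persist} and lower semicontinuity, $G_u-f^\omega$ has finite quadratic variation as a function with values in $H^1$. It therefore has one-sided limits in $H^1$ at every point, including $t=\infty$ if $I$ is unbounded. Since it is continuous in $L^2$, it is continuous in $H^1$.
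\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
For positive times, combine Proposition~\ref{prop:cases} with Theorem~\ref{thm:crit}. In case (d), take $I=[0,n]$ for all integers $n$ and use uniqueness. For negative times, apply the result to $\bar f$ and $(\overline{g_{-k}})$, which satisfy the same assumptions, and use the symmetry $u(t)\mapsto\overline{u(-t)}$.
\end{proof}

\appendix

\section{Two consequences of the local conservation laws}

\begin{proof}[Proof of Lemma~\ref{lem:virial}]
Define the following functions of $(t,s)$:
\begin{gather*}
\rho_j=\int|v_j|^2dx',\qquad p_j=2\im\int\overline{v_j}\,\partial_sv_j\,dx',\\
\Theta_j=\int\big(4|\partial_sv_j|^2-\partial_s^2|v_j|^2+\mu_j|v_j|^4\big)dx' .
\end{gather*}
The equations give
\begin{align*}
\partial_t\rho_j+\partial_sp_j&=2\im\int\overline{v_j}e_j\,dx',\\
\partial_tp_j+\partial_s\Theta_j&=4\re\int\overline{e_j}\,\partial_sv_j\,dx'-2\partial_s\re\int\overline{v_j}e_j\,dx' .
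\end{align*}
Let
\[
\mathcal I=\iint_{s>s'}\big(p_1(s)\rho_2(s')-\rho_1(s)p_2(s')\big)\,ds\,ds' .
\]
We have $\|\rho_j\|_1\lesssim1$ and $\|p_j\|_1+\|\rho_j\|_\infty\lesssim M$. Hence $|\mathcal I|\lesssim M$ and
\[
\mathcal I'=\int\big(\Theta_1\rho_2+\rho_1\Theta_2-2p_1p_2\big)ds+O\big(M(\|e_1\|_2+\|e_2\|_2)\big).
\]
The terms containing $\mu_j$ are nonnegative. After an integration by parts in $s$, the other terms in the integral add up to
\[
4\iiint\Big(|\partial_sv_1|^2|v_2|^2+|v_1|^2|\partial_sv_2|^2+2\re\big(\overline{v_1}\partial_sv_1\,\overline{v_2}\partial_sv_2\big)\Big)=4\iiint|\partial_s(v_1\overline{v_2})|^2 .
\]
Here $v_1$ is evaluated at $(s,x')$ and $v_2$ at $(s,x'')$. Integrating in time proves the lemma.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:tight}]
Let $K=M^{14}$ and $D=M^{100}$. Tile $\R^3$ with cubes $\square$ of side $D$, and let $3\square$ denote the concentric triple of $\square$. Let $\Gamma$ be the union of the cubes for which
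\[
\sum_k\|Q_kf\|_{L^2(3\square)}^2>1/D .
\]
There are $O(D)$ such cubes, so $\Gamma$ consists of $O(D^4)$ unit cubes.

For any other cube $\square$, choose $0\le\chi\le1$ equal to $1$ on $\square$, supported in $3\square$, and with $|\nabla\chi|\lesssim1/D$. Since $|g_k|\le R\jb{k}$, Cauchy--Schwarz gives
\[
\|\chi w_K(0)\|_2\lesssim K^{5/2}D^{-1/2}\le M^{-6}.
\]
If $(i\partial_t+\Delta)v=\mu F(v)+e$ with $\mu$ real, the local conservation of mass gives
\[
\Big|\frac d{dt}\|\chi v\|_2\Big|\lesssim D^{-1}\|\nabla v\|_2+\|e\|_2 .
\]
We apply this to $w_K$. Here $\|\nabla w_K\|_2\lesssim K$, and by \eqref{eq:Z2} and \eqref{eq:mor},
\[
\|F(u)-F(w_K)\|_{L^1L^2}\lesssim K^{-1/2}L^{1/2}\le M^{-6}.
\]
We then apply it to the free evolutions of $w_K(t)$ and $w_K(0)$. Since $TK/D\le M^{-6}$, the function
\[
h=e^{is\Delta}\big(G_u(t)-u(0)\big)=e^{i(s-t)\Delta}w_K(t)-e^{is\Delta}w_K(0)
\]
has $L^2$ norm $O(M^{-6})$ on every unit cube outside $\Gamma$.

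The same formula for $h$ holds with $w$ in place of $w_K$, so $\|h\|_{H^1}\lesssim L$. On a unit cube we have $\|h\|_{L^3}^3\lesssim\|h\|_{L^2}\|h\|_{H^1}^2$. Summing over the unit cubes gives $\|h\|_{L^3(\Gamma^c)}^3\lesssim M^{-6}L^2\le M^{-4}$, which proves the lemma for large $L$.
\end{proof}

\end{document}
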